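# Local C⁰-rigidity of Legendrians, coisotropic submanifolds and characteristic foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitroglou Rizell and Sullivan proved that a smooth image of a properly embedded Legendrian under a compactly supported contact homeomorphism is Legendrian. We prove a purely local version, with conclusions for images that are not differentiable at all. We then prove the full contact analogue of the Humilière–Leclercq–Seyfaddini theorem. In any contact manifold, a smooth image of a coisotropic submanifold under a contact homeomorphism is coisotropic, and the homeomorphism preserves the characteristic foliation, including its singular set and singular leaves. No assumption is made on conformal factors.

## 1. Introduction

### 1.1 Definitions

Throughout, $(M,\xi)$ and $(M',\xi')$ are contact manifolds of dimension $2n+1\ge3$, not necessarily compact or coorientable. Submanifolds are embedded, without boundary, and smooth unless stated otherwise. They need not be closed subsets.

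A continuous map $h:M\to M'$ is a **contact limit** if every point has a neighbourhood on which $h$ is a uniform limit of smooth contact embeddings. A **contact homeomorphism** is a contact limit that is a homeomorphism. This includes all homeomorphisms that are $C^0$-limits of contactomorphisms.

Let $\alpha$ be a local contact form with Reeb field $R$. For a covector $\theta$, define $\theta^\sharp\in\xi$ by $d\alpha(\theta^\sharp,\cdot)|_\xi=-\theta|_\xi$. The contact vector field $X_H$ of a function $H$, whose flow we write $\phi_H^t$, satisfies
$$X_H=HR+(dH)^\sharp,\qquad dH(X_H)=dH(R)\,H. \tag{1}$$
In Darboux coordinates, where $\alpha=dz-y\,dx$, the flow is given by
$$\dot x=-H_y,\qquad \dot y=H_x+yH_z,\qquad \dot z=H-y\cdot H_y. \tag{2}$$

For a $C^1$ submanifold $C$, put $E_p=T_pC\cap\xi_p$. Its symplectic orthogonal in $\xi_p$ is
$$E_p^\perp=\{\theta^\sharp:\theta|_{T_pC}=0\}.$$
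As in [RZ, U], $C$ is **coisotropic** if $E_p^\perp\subset E_p$ for all $p$. This forces $\dim E_p\ge n$, so the coisotropic submanifolds of dimension at most $n$ are exactly the Legendrians. Every hypersurface is coisotropic. A point $p\in C$ is **singular** if $T_pC\subset\xi_p$, and **regular** otherwise.

Let $C$ be smooth and coisotropic, of codimension $r$. The fields $X_G$, for locally defined $G$ vanishing on $C$, are tangent to $C$ and span $E^\perp$. Their integral curves in $C$ are the **characteristic curves**. A **leaf** is a class of points joined by chains of characteristic curves. Regular leaves have dimension $r$ and singular leaves have dimension $r-1$ (see Section 5). For a hypersurface this is the usual singular characteristic foliation.

For an arbitrary set $S$ and $q\in S$, define in any chart
$$T_q^-S=\{\lim c_j(a_j-q)\},\qquad T_q^+S=\{\lim c_j(a_j-a_j')\},$$
where $c_j>0$ and $a_j,a_j'\in S$ tend to $q$. Following Kashiwara–Schapira [KS], call $S$ **involutive at $q$** if $\theta^\sharp\in T_q^-S$ for every covector $\theta$ vanishing on $T_q^+S$. This property passes to supersets of $S$. For a $C^1$ submanifold both cones are the tangent space, so it means $E_q^\perp\subset E_q$.

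### 1.2 Previously known results

The literature is quoted from memory, and my novelty claims are relative to this list.

* **Legendrians.** Dimitroglou Rizell and Sullivan [DRS, Theorem A] consider contactomorphisms supported in a fixed compact set and converging to a homeomorphism. They prove that a smooth image of a properly embedded Legendrian is Legendrian. Earlier partial results are due to Nakamura, Rosen–Zhang, Usher, Stokić, and the same authors.
* **Coisotropics, with control on conformal factors.** Smooth images of coisotropics are coisotropic if the conformal factors converge uniformly (Rosen–Zhang [RZ]) or satisfy local lower bounds (Usher [U]).
* **Cosphere bundles.** Asano, Ike, Kuo and Li [AIKL] treat limits of compactly supported contactomorphisms of standard cosphere bundles. They show that smooth images of coisotropics, not necessarily properly embedded, are coisotropic. They also obtain invariance results for Maslov data and sheaf categories, which I do not address.
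* **Characteristic foliations.** Serraille and Stokić [SS] prove that contact homeomorphisms preserve the singular points and leaves of characteristic foliations of surfaces in contact 3-manifolds.

The symplectic model is [HLS]: a smooth image of a coisotropic under a symplectic homeomorphism is coisotropic, and leaves go to leaves.

I also recall a 2024 preprint of Stokić announcing a contact homeomorphism of $\mathbb R^5$ that takes a Legendrian disc to a smooth nowhere Legendrian disc. As I remember it, that statement is incompatible both with [AIKL] and with Theorem A below. I cannot check its present status. Remark 3.2 isolates the short argument that excludes such an example.

### 1.3 New results

**Theorem A.** *Let $h:M\to M'$ be a contact limit and $\Lambda\subset M$ any Legendrian submanifold. Assume $h^{-1}(h(p))=\{p\}$ for all $p\in\Lambda$, as is automatic for a contact homeomorphism.*

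1. *The set $h(\Lambda)$ is involutive at each of its points.*
2. *If $h(\Lambda)$ is a $C^1$ submanifold, it is Legendrian.*
3. *Suppose that, in some Darboux chart, $h(\Lambda)$ is a graph $\{(x,w(x),u(x)):x\in O\}$, with $O\subset\mathbb R^n$ open and $w,u$ merely continuous. Then $u$ is $C^1$ and $w=du$.*

Part 3 is sharp. For every $C^1$ function $u$, the map $(x,y,z)\mapsto(x,y+du,z+u)$ is a contact homeomorphism taking the zero section to the 1-jet of $u$.

**Theorem B.** *Let $h:M\to M'$ be a contact homeomorphism, $C\subset M$ any coisotropic submanifold, and $C'=h(C)$.*

1. *If $C'$ is a $C^1$ submanifold, it is coisotropic.*

*If $C'$ is smooth, then also:*

2. *$h$ maps the singular set of $C$ onto the singular set of $C'$.*
3. *$h$ maps every leaf of $C$, regular or singular, onto a leaf of $C'$.*
4. *Suppose that $\xi,\xi'$ are cooriented by contact forms and that the approximating embeddings preserve coorientations. Let $C,C'$ be hypersurfaces with defining functions $F,F'$ such that $F$ and $F'\circ h$ have the same sign. Then $h$ preserves the orientations of the regular leaves given by $X_F$ and $X_{F'}$.*

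Near a regular point, the local leaf space is a contact manifold, the *reduction* of $C$.

**Corollary C.** *Suppose $C'$ is smooth. At each regular point, $h$ induces a germ of homeomorphism $\bar h$ between the reductions. If the image of a Legendrian under $\bar h$ is a $C^1$ submanifold, it is Legendrian. In particular, if $\bar h$ is a $C^1$ diffeomorphism, it preserves the contact structures.*

Theorem A(2) contains the main theorem of [DRS]. It needs neither properness nor globally defined approximations, and A(1) and A(3) need no differentiability of the image. Theorem B(1) removes the conformal-factor hypotheses of [RZ, U], and the cosphere-bundle and global-approximation hypotheses of [AIKL]. Theorem B(2)–(3) extends [SS] to every dimension and codimension. To my knowledge, A(3), B(2)–(4) and Corollary C are new for $n\ge2$ even for compactly supported contact homeomorphisms of $\mathbb R^{2n+1}$.

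**Credit for ideas.** The use of non-negative isotopies in this problem comes from [DRS], which builds on work of Stokić. Local energy inequalities as a test for coisotropy are due to Usher [U]. Their link with tangent cones appears in symplectic work of Guillermou–Viterbo [GV]. Detecting leaves by the Lagrangians containing them is from [HLS]. The main new steps are an energy inequality that is insensitive to conformal factors (Proposition 3.1) and the treatment of singular points.

Besides standard contact topology, we use Theorem 2.1 below and two classical facts about ODEs.

* **Nagumo's theorem** [AC, Chapter 4]. Let $S\subset\mathbb R^N$ be locally closed, and let $X$ be a continuous vector field with $X(a)\in T_a^-S$ for all $a\in S$. Then each point of $S$ is the start of an integral curve that stays in $S$ for a positive time.
* **The unstable manifold theorem** [K]. Through a zero of a smooth vector field, hyperbolic or not, there passes a smooth disc $W^u$ tangent to the sum of the generalized eigenspaces whose eigenvalues have positive real part. It is invariant in backward time, and its points converge to the zero in backward time.

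## 2. The order on Legendrians

Let $J=J^1\mathbb T^n$, with $\alpha=dz-y\,dx$. Write $j^1f=\{(x,df(x),f(x))\}$, $Z=j^10$ and $o=(0,0,0)$.

For closed Legendrians, write $L_0\preceq L_1$ if there is a Legendrian isotopy $\iota_t$ from $L_0$ to $L_1$ that is non-negative, meaning $\alpha(\partial_t\iota_t)\ge0$. This relation is transitive and is preserved by coorientation-preserving contactomorphisms. Clearly $f\le g$ implies $j^1f\preceq j^1g$. The converse is our only rigidity input.

**Theorem 2.1** (Chernov–Nemirovski [CN, §5]; see also [CFP]). *If $j^1f\preceq j^1g$, then $f\le g$.*

The general case reduces to $f=0$ by subtracting the 1-jet of $f$.

**Lemma 2.2.** *If $j^1f\preceq L$, then over every $x_0\in\mathbb T^n$ there is a point of $L$ with $z\ge f(x_0)$.*

*Proof.* Suppose this fails at $x_0$. Choose a constant $K$ larger than all values of $z$ on an isotopy from $j^1f$ to $L$. By compactness of $L$, there is a smooth $g\le K$ with $g(x_0)<f(x_0)$ and $L\subset\{z<g(x)\}$.

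The Legendrian link $(j^1f,j^1K)$ is isotopic to $(L,j^1K)$. Linear interpolation from $K$ to $g$ then isotopes it to $(L,j^1g)$. By Legendrian isotopy extension [G, Theorem 2.6.2], an ambient contact isotopy takes the first link to the last.

Since $j^1f\preceq j^1K$, we get $L\preceq j^1g$. Hence $j^1f\preceq j^1g$, contradicting Theorem 2.1. ∎

## 3. An energy inequality

### 3.1 Local set-up

Let $h,\Lambda$ be as in Theorem A. Fix $p\in\Lambda$, put $q=h(p)$, and let $\alpha'$ be any contact form near $q$. Identify the germ of $(M,\Lambda,p)$ with that of $(J,Z,o)$.

Choose a small closed ball $B$ centred at $o$, and contact embeddings $h_k$ of a neighbourhood of $B$ into the domain of $\alpha'$ that converge uniformly to $h$. Pass to a subsequence and, if necessary, change the identification by $(x,y,z)\mapsto(x,-y,-z)$. We may then assume that each $h_k^*\alpha'$ is a positive multiple of $\alpha$ on $B$. Put
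$$A=h(Z\cap B),\qquad A_k=h_k(Z\cap B).$$

Since $q\notin h(\partial B)$, there is a connected open $V\ni q$ whose closure misses $h(\partial B)$. For large $k$, the set $V\cap h_k(B)=V\cap h_k(\operatorname{int}B)$ is nonempty, open and closed in $V$. Therefore
$$V\subset h_k(\operatorname{int}B).$$
So if $\chi$ is a contactomorphism compactly supported in $V$, then $h_k^{-1}\chi h_k$ extends by the identity to a contactomorphism of $J$. We denote it by $\widehat\chi$, suppressing $k$.

Fix an open $W\ni q$ with compact closure in $V$. Fix a smooth $\rho\ge0$, compactly supported in $V$, with $\rho=1$ on $W$. Write $T_s=\phi_\rho^s$.

If $h$ is a homeomorphism, compactness of $B$ gives
$$b_k\in B,\quad h_k(b_k)\to v\quad\Longrightarrow\quad b_k\to h^{-1}(v), \tag{3}$$
and likewise along subsequences. Hence $V\subset h(\operatorname{int}B)$, and $h_k^{-1}\to h^{-1}$ locally uniformly on $V$. Since every point lies on a Legendrian, **the inverse of a contact homeomorphism is a contact homeomorphism.**

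### 3.2 The inequality

**Proposition 3.1.** *For every open $U\ni q$ there is $\varepsilon>0$ with the following property. Let $\phi_t$, $t\in[0,1]$, be the contact isotopy generated by a Hamiltonian $H_t$ compactly supported in $W$. If $|H_t|<\varepsilon$ on $\phi_t(A)$ for all $t$, then $\phi_1(A)\cap U\neq\emptyset$.*

*Proof.* Choose an open $U_0\ni o$ with $\overline{U_0}\subset\operatorname{int}B$ and $h(\overline{U_0})\subset U$. Choose a bump function $f$ on $\mathbb T^n$ with $f(0)>0$, such that
$$(x,t\,df(x),tf(x))\in U_0\qquad\text{for } x\in\operatorname{supp}f,\ t\in[0,1].$$
Cutting off the Hamiltonian $f(x)$ gives a contactomorphism $\psi$ of $J$, supported in $U_0$, with $\psi(Z)=j^1f$.

Let $B^+=B\cap\{z\ge f(0)\}$. By the hypothesis on $h$, the compact sets $h(B^+)$ and $A$ are disjoint. Choose $\varepsilon>0$ so small that
$$T_{2\varepsilon}(A)\cap h(B^+)=\emptyset,\qquad T_{-\varepsilon}\big(h(\overline{U_0})\big)\subset U.$$

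Suppose $\phi_t$ satisfies the hypothesis but $\phi_1(A)\cap U=\emptyset$. By compactness and uniform convergence, we can fix $k$ so large that:

* (a) $|H_t|<\varepsilon$ on $\phi_t(A_k)$ for all $t$;
* (b) $T_\varepsilon\phi_1(A_k)\cap h_k(\overline{U_0})=\emptyset$;
* (c) $T_{2\varepsilon}(A_k)\cap h_k(B^+)=\emptyset$.

Since $H_t$ vanishes outside $W$, (a) gives $|H_t|\le\varepsilon\rho$ on $\phi_t(A_k)$. For $a\in A_k$ we have
$$\frac{d}{dt}T_{\varepsilon t}\phi_t(a)=DT_{\varepsilon t}\big(X_{\varepsilon\rho+H_t}(\phi_ta)\big),$$
$$\frac{d}{dt}T_{\varepsilon(1+t)}\phi_{1-t}(a)=DT_{\varepsilon(1+t)}\big(X_{\varepsilon\rho-H_{1-t}}(\phi_{1-t}a)\big).$$
So $\alpha'$ is non-negative on both velocities. Conjugation by $h_k$ preserves these signs, whatever its conformal factor. With $L=\widehat T_\varepsilon\widehat\phi_1(Z)$, we obtain
$$Z\preceq L\preceq\widehat T_{2\varepsilon}(Z).$$

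By (b), $L$ misses $U_0$, so $\psi(L)=L$. Therefore
$$j^1f=\psi(Z)\preceq\psi(L)=L\preceq\widehat T_{2\varepsilon}(Z).$$
By (c), $\widehat T_{2\varepsilon}(Z)\subset\{z<f(0)\}$. This contradicts Lemma 2.2. ∎

**Remark 3.2.** This already proves the local form of the theorem of [DRS]. Suppose $h(\Lambda)$ is a smooth $n$-manifold with $T_qh(\Lambda)\not\subset\xi'_q$. Choose $H$ compactly supported in $W$ and vanishing on $h(\Lambda)$, with $X_H(q)$ not tangent to $h(\Lambda)$. By (1), $H$ vanishes on $\phi_H^t(A)$. But $q\notin\phi_H^t(A)$ for small $t>0$, contradicting the proposition.

For nonsmooth images we use the following form. Here $R$ is the Reeb field of $\alpha'$.

**Lemma 3.3.** *Let $q\in U\subset D\subset W$, with $U,D$ open, and let $\tau>0$. Let $F_j$ be smooth functions on $D$ such that:*

* *$F_j$ and $dF_j(R)$ are uniformly bounded;*
* *$F_j\to0$ uniformly on $A\cap D$;*
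* *the trajectories $\phi_{F_j}^t(U)$, $0\le t\le\tau$, stay in a compact set $D'\subset D$ independent of $j$.*

*Then $\phi_{F_j}^\tau(U)$ meets $A$ for all large $j$.*

*Proof.* Let $G_j=\chi F_j$, where $\chi$ is a fixed cutoff compactly supported in $D$ and equal to $1$ near $D'$. Then $|dG_j(R)|\le K$ for some $K$ independent of $j$. By (1),
$$|G_j\circ\phi_{G_j}^t|\le e^{K|t|}|G_j|.$$
So the Hamiltonian $-\tau G_j$ of the isotopy $\phi_{G_j}^{-\tau t}$ tends to zero uniformly along the images of $A$. By Proposition 3.1, $\phi_{G_j}^{-\tau}(A)$ meets $U$ for large $j$. Finally, $\phi_{G_j}^\tau=\phi_{F_j}^\tau$ on $U$. ∎

### 3.3 A comparison principle

**Lemma 3.4.** *Assume that $h$ is a homeomorphism. Let $G$ be smooth and compactly supported in $W$. Let $g_t=h^{-1}\phi_G^th$, extended by the identity to a continuous flow on $J$. Suppose $G\ge0$ on $h(j^1f\cap B)$, where $f$ is smooth.*

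*Then for every $t\ge0$ and $x\in\mathbb T^n$ there is $a\in j^1f$ such that $g_t(a)$ lies over $x$ and $z(g_t(a))\ge f(x)$.*

*Proof.* The function $G_i=G+\rho/i$ is non-negative on $\{G>-1/i\}$, which is a neighbourhood of $h(j^1f\cap B)$. Choose $k_i\to\infty$ with $G_i\ge0$ on $h_{k_i}(j^1f\cap B)$.

By (1), the flow of $G_i$ preserves the sign of $G_i$. Conjugating by $h_{k_i}$, we get
$$j^1f\preceq\widehat{\phi_{G_i}^t}(j^1f).$$
Lemma 2.2 gives $a_i\in j^1f$ whose image under $\widehat{\phi_{G_i}^t}$ lies over $x$ at height at least $f(x)$. By (3), these maps converge uniformly to $g_t$. Take $a$ to be a limit point of the $a_i$. ∎

## 4. Proof of Theorem A

We use one elementary observation twice. If $0\in S\subset\mathbb R^N$ and $v\notin T_0^-S$, then for some $\kappa>0$ the set $S$ misses the truncated cone
$$\Gamma(v,\kappa)=\{s\zeta:\ 0<s\le\kappa,\ |\zeta-v|\le2\kappa\}.$$

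**Part 1.** It suffices to show that $A$ is involutive at $q$. Take coordinates centred at $q$ and regard covectors at $q$ as linear functions. Suppose $\theta$ vanishes on $T_q^+A$ but $v=\theta^\sharp\notin T_q^-A$. Fix $\kappa$ with $A\cap\Gamma(v,\kappa)=\emptyset$.

For any $\eta>0$, the function $\theta$ is $\eta$-Lipschitz on $A\cap D$ whenever $D\subset W$ is a ball about $q$ of sufficiently small radius $\delta$. Otherwise normalized secants would accumulate at a vector of $T_q^+A$ not annihilated by $\theta$.

Extend $\theta|_{A\cap D}$ to an $\eta$-Lipschitz function on $\mathbb R^{2n+1}$. Mollify it and subtract constants to obtain smooth uniform approximations $u_j$ with $u_j(0)=0$ and $|du_j|\le\eta$. Then $F_j=\theta-u_j$ tends to zero uniformly on $A\cap D$. On $D$ we have
$$|dF_j-\theta|\le\eta,\qquad |F_j|\le(|\theta|+\eta)\delta.$$
By (1), choosing first $\eta$ and then $\delta$ small ensures $|X_{F_j}-v|\le\kappa$ on $D$ for all $j$.

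Choose $0<\tau\le\kappa$ with $\tau(|v|+2\kappa)\le\delta/2$. Let $U$ be the open ball of radius $\tau\kappa$ about $q$. Trajectories starting in $U$ stay in the closed ball of radius $\delta/2$ up to time $\tau$, and they end within $2\tau\kappa$ of $\tau v$. So $\phi_{F_j}^\tau(U)\subset\Gamma(v,\kappa)$ misses $A$, contradicting Lemma 3.3.

**Part 2.** The manifold $h(\Lambda)$ is a countable union of homeomorphic images of compact subsets of $\Lambda$. By Baire's theorem and invariance of domain, its dimension is at most $n$. By Part 1 it is coisotropic, hence Legendrian.

**Part 3.** Let $S=\{(x,u(x)):x\in O\}\subset\mathbb R^{n+1}$. We claim that, for every $x_0\in O$ and every unit vector $v$,
$$(v,\,w(x_0)\cdot v)\in T^-_{(x_0,u(x_0))}S. \tag{4}$$
Apply the strict contactomorphism
$$(x,y,z)\mapsto\big(x-x_0,\ y-w(x_0),\ z-u(x_0)-w(x_0)\cdot(x-x_0)\big),$$
followed by a simultaneous orthogonal change of $x$ and $y$. We may thus assume $x_0=0$, $w(0)=0$, $u(0)=0$ and $v=e_1$. Use the local set-up at $q=0$ with $\alpha'=dz-y\,dx$, taking $B$ so small that $A$ lies in the chart.

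If (4) fails, then $S$ misses some $\Gamma=\Gamma((e_1,0),\kappa)$. Choose $c>0$ with $\{|(x,z)|\le c,\ |y|\le2c\}\subset W$. Let $\beta(y)$ be a cutoff supported in $\{|y|<c\}$ and equal to $1$ on $\{|y|\le c/2\}$. Put
$$K=\sup\big(|\nabla\beta|+|\beta-y\cdot\nabla\beta|\big).$$
Choose $0<\delta\le c$ such that $w$ is defined on $\{|x|\le\delta\}$ and satisfies $|w|<\min(c/2,\kappa/K)$ there. On this ball, approximate the first component of $w$ uniformly by smooth functions $b_j$ with $|b_j|\le\kappa/K$.

On $D=\{|(x,z)|<\delta,\ |y|<2c\}$, define
$$F_j=\beta(y)\,b_j(x)-y_1.$$
These functions are uniformly bounded, satisfy $dF_j(R)=0$, and tend to zero uniformly on $A\cap D$. By (2), their flows are
$$\dot x=e_1-b_j\nabla\beta,\qquad \dot y=\beta\,\nabla b_j,\qquad \dot z=b_j\,(\beta-y\cdot\nabla\beta).$$
Although $\nabla b_j$ is uncontrolled, the factor $\beta$ prevents trajectories from leaving $\{|y|<c\}$. Moreover $|(\dot x,\dot z)-(e_1,0)|\le\kappa$.

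Choose $0<\tau\le\kappa$ with $\tau(1+2\kappa)\le\delta/2$, and put $U=\{|(x,z)|<\tau\kappa,\ |y|<c\}$. Trajectories from $U$ stay in $\{|(x,z)|\le\delta/2,\ |y|\le c\}$ up to time $\tau$. At time $\tau$ their $(x,z)$-coordinates lie in $\Gamma$, so they are not in $A$. This contradicts Lemma 3.3 and proves (4).

Now apply Nagumo's theorem to $S$ and the continuous field $(v,w(x)\cdot v)$. It gives
$$u(x+tv)-u(x)=\int_0^t w(x+sv)\cdot v\,ds$$
for small $t\ge0$. Taking $v=\pm e_i$ shows that $\partial_iu$ exists and equals the continuous function $w_i$. ∎

**Corollary 4.1.** *Let $h$ be a contact homeomorphism, $\Lambda$ a Legendrian, and $G$ a locally defined smooth function vanishing on $h(\Lambda)$. An integral curve of $X_G$ that lies in $h(\Lambda)$ at some time lies in $h(\Lambda)$ at all nearby times.*

*Proof.* The set $S=h(\Lambda)$ is locally closed. At each $a\in S$ in the domain of $G$, the covector $dG_a$ vanishes on $T_a^+S$. Theorem A(1) gives $\pm X_G(a)=(\pm dG_a)^\sharp\in T_a^-S$. Apply Nagumo's theorem and uniqueness of integral curves. ∎

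## 5. Local structure of smooth coisotropic submanifolds

This section is classical smooth geometry. We include proofs because the singular case matters below.

**Lemma 5.1.** *Let $C$ be coisotropic of codimension $r$, and let $p\in C$. Put $d=\dim E_p^\perp$, so that $d=r$ if $p$ is regular and $d=r-1$ if $p$ is singular. There are Darboux coordinates centred at $p$, with $x=(x',x'')$, $y=(y',y'')$ and $x',y'\in\mathbb R^d$, in which*
$$C=\{y'=0,\ (x'',y'',z)\in\Sigma\}.$$
*Here $\Sigma\subset\mathbb R^{2(n-d)+1}$ is open if $p$ is regular. If $p$ is singular, $\Sigma$ is a hypersurface tangent to the contact plane at $0$.*

*Proof.* We induct on $d$. For $d=0$, any Darboux chart works.

If $d\ge1$, choose $H$ vanishing on $C$ with $X_H(p)\ne0$. Straighten $X_H$ to $-\partial_{x_1}$ and choose a contact form invariant under this field. It has the form $\beta-v\,dx_1$, where $\beta$ and $v$ live on the $2n$-manifold $\{x_1=0\}$ and $v(p)=0$.

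The contact condition gives $\beta\wedge(d\beta)^{n-1}\neq0$ at $p$. By the Pfaff–Darboux theorem, $\beta=\mu\,(dz-\sum_{i\ge2}y_i\,dx_i)$ with $\mu\ne0$. Setting $y_1=v/\mu$ gives Darboux coordinates in which $\{H=0\}=\{y_1=0\}$.

Since $\partial_{x_1}$ is tangent to $C$, locally $C=\mathbb R_{x_1}\times\{y_1=0\}\times C_1$ with $C_1\subset\mathbb R^{2n-1}$. Both $E$ and $E^\perp$ split off $\mathbb R\partial_{x_1}$. So $C_1$ is coisotropic of codimension $r-1$, and its origin has the same type as $p$.

Apply the induction hypothesis to $C_1$. A contact change of coordinates $\varphi$ of $\mathbb R^{2n-1}$ that multiplies the form by a function $\nu$ lifts to the contact map $(x_1,y_1,\zeta)\mapsto(x_1,\nu(\zeta)y_1,\varphi(\zeta))$. This completes the induction. ∎

If $r=n+1$, then $C$ is Legendrian, all its points are singular, and its leaves are its components. For $r\le n$ there are two local models.

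**Regular model.** In a small coordinate box $Q$ we have $C=\{y'=0\}$. The local leaves are the $r$-dimensional fibres of
$$\pi=(x'',y'',z):C\cap Q\to\mathbb R^{2(n-r)+1}.$$
The preimage under $\pi$ of a Legendrian is a Legendrian of $M$ contained in $C$. When $r=n$, we regard points of $\mathbb R$ as Legendrians.

**Singular model.** Put $m=n-r+1\ge1$. Locally $C=\Delta\times\Sigma$, where $\Delta$ is an open $(r-1)$-cube and $\Sigma=\{z=u(x'',y'')\}$ has dimension $2m$. The form $\alpha|_C$ is the pullback of $\lambda=\alpha|_\Sigma$, and $\omega=d\lambda$ is symplectic. Define $Y$ by $\iota_Y\omega=\lambda$.

Along $C$ we have $X_{y_i}=-\partial_{x_i}$ for $i\le r-1$, and $X_{z-u}=Y$. These $r$ Hamiltonians generate the ideal of functions vanishing on $C$. Hence the local leaves are the products of $\Delta$ with the orbits of $Y$. The singular set is $\Delta\times\{Y=0\}$.

The identity $\mathcal L_Y\omega=\omega$ has two consequences.

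* The field $Y$ vanishes on no open set. So **regular points are dense** in $C$.
* The map $DY(0)-\frac12\mathrm{Id}$ is infinitesimally symplectic. So the spectrum of $DY(0)$, with multiplicities, is invariant under $\mu\mapsto1-\mu$. At least $m$ eigenvalues therefore have real part at least $\frac12$, and the unstable manifold of $0$ satisfies
$$\dim W^u\ge m\ge1. \tag{5}$$

## 6. Proofs of Theorem B and Corollary C

By invariance of dimension, $C$ and $C'$ have the same codimension $r$. If $r=n+1$, Theorem B follows from Theorem A(2). Assume from now on that $r\le n$.

### Step 1. The image is coisotropic

Every regular point $p$ lies on a Legendrian contained in $C$. By Theorem A(1), $C'$ is involutive, hence coisotropic, at $h(p)$. Such points are dense in $C'$.

Coisotropy at a point says that $\theta_1(\theta_2^\sharp)=0$ for all conormal covectors $\theta_1,\theta_2$ there. On a $C^1$ submanifold this is a closed condition. This proves B(1).

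From now on $C'$ is smooth. Anything we prove for $h$ then also applies to $h^{-1}$.

### Step 2. A first integral

*Let $(Q,\pi)$ be a regular model for $C$. Then $I=\pi\circ h^{-1}$ is constant along every characteristic curve of $C'$ contained in $h(Q)$.*

Let $\gamma$ be such a curve, generated by a function $G$ vanishing on $C'$, and let $\zeta=I(\gamma(t_0))$. Choose Legendrians $\ell_1,\ell_2\subset\mathbb R^{2(n-r)+1}$ with $\ell_1\cap\ell_2=\{\zeta\}$. If $r=n$, take both equal to $\{\zeta\}$.

The function $G$ vanishes on both sets $h(\pi^{-1}\ell_i)$. By Corollary 4.1, $\gamma(t)$ lies in both for $t$ near $t_0$. So $I\circ\gamma$ is locally constant, hence constant.

### Step 3. Regular points go to regular points

Suppose $p$ is regular and $q=h(p)$ is singular. Take a regular model $(Q,\pi)$ at $p$, and a singular model $\Delta\times\Sigma\subset h(Q)$ at $q$ with Darboux form $\alpha'$.

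*A dimension count.* By Step 2 and continuity, $I$ vanishes on $P=\Delta\times W^u$. So $h^{-1}$ embeds $P$ in the $r$-dimensional cube $\pi^{-1}(0)$. Invariance of domain gives $r-1+\dim W^u\le r$. By (5),
$$\dim W^u=m=1,\qquad r=n.$$

*The remaining case.* Now $C\cap Q=\{y=0\}$ and $I=z\circ h^{-1}$. Regard $Q$ as a subset of $J$, and use the set-up of Section 3.1 for $\Lambda=Z\cap Q$ and the form $\alpha'$. The possible sign change in that set-up preserves the model $\{y=0\}$. We define $I$ after making it.

By invariance of domain, $P$ is open in $I^{-1}(0)=h(Z\cap Q)$. Choose coordinates $(s_1,s_2)$ on the surface $\Sigma$, centred at $0$, with $W^u=\{s_2=0\}$. In a small box about $q$ in $C'$, the zero set of $I$ is then exactly $\{s_2=0\}$. Since $I$ takes both signs near $q$, we may replace $s_2$ by $-s_2$ if necessary so that, in this box,
$$\operatorname{sign}I=\operatorname{sign}s_2.$$

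Along $W^u$ near $0$, the field $Y$ is a positive multiple of $s_1\partial_{s_1}$. Hence $\alpha'$ vanishes on $TP$, while $\alpha'(\partial_{s_2})=\omega(Y,\partial_{s_2})$ changes sign with $s_1$. Choose $q_1\in P\cap W$ in the box with $\alpha'(\partial_{s_2})<0$ at $q_1$.

The point $q_1$ is regular. The regular model at $q_1$ provides a local contact vector field $X$ tangent to $C'$ with $\alpha'(X)>0$, namely one of $\pm\partial_z$ in that model. Since $\alpha'|_{TP}=0$, we have $ds_2(X)<0$ at $q_1$.

Cut off the Hamiltonian $\alpha'(X)$ to obtain $G\ge0$, compactly supported in $W$, with $X_G=X$ near $q_1$. There is then a neighbourhood $P_1$ of $q_1$ in $P$ such that
$$I<0\ \text{ on }\ \phi_G^t(P_1)\quad\text{for all small }t>0. \tag{6}$$

Write $h^{-1}(q_1)=(x_*,0,0)$. Lemma 3.4 with $f=0$ gives $a_t\in Z$ such that $g_t(a_t)$ lies over $x_*$ and $z(g_t(a_t))\ge0$. As $t\to0$, the maps $g_t$ tend uniformly to the identity, so $a_t\to h^{-1}(q_1)$. Thus $h(a_t)\in P_1$ for small $t>0$, and (6) gives
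$$z(g_t(a_t))=I\big(\phi_G^t(h(a_t))\big)<0.$$
This is a contradiction. Applying the result to $h^{-1}$ as well proves B(2).

### Step 4. Leaves go to leaves

By symmetry, it suffices to show that $h^{-1}$ maps each characteristic curve of $C'$ into one leaf. This is local in time. So let $G$ vanish on $C'$ near $h(p)$, and put $g_t=h^{-1}\phi_G^th$ near $p$. We must show that $g_t(p)$ lies in the leaf of $p$ for small $|t|$.

If $p$ is regular, this is Step 2.

Let $p$ be singular, with model $\Delta\times\Sigma$ and $p=(0,0)$. The local flow $\phi_G^t$ preserves $C'$ and $\xi'$. By B(2), $g_t$ therefore preserves both the regular and the singular set of $C$.

By (5), there is a nonconstant orbit $\sigma:(-\infty,0]\to\Sigma$ of $Y$ with $\sigma(s)\to0$ as $s\to-\infty$. The set
$$\bar\sigma=\sigma((-\infty,0])\cup\{0\}$$
is compact, and $0$ is the only zero of $Y$ in it. Choose $\tau>0$ and a neighbourhood $N$ of $p$ in $C$ such that
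$$g_t(N)\subset\Delta\times(\Sigma\setminus\{\sigma(0)\})\qquad\text{for }|t|\le\tau.$$

For $s\ll0$, the point $p_s=(0,\sigma(s))$ is regular and lies in $N$. Let $c(t)$ be the $\Sigma$-component of $g_t(p_s)$. It never equals $\sigma(0)$. It never equals $0$ either, because $g_t(p_s)$ is regular. Hence, inside $[-\tau,\tau]$,
$$\{t:c(t)\in\bar\sigma\}=\{t:c(t)\in\sigma((-\infty,0))\}.$$
The left side is closed. The right side is open: by Step 2, the curve $g_t(p_s)$ stays locally in one local leaf, which is locally the product of $\Delta$ with a short orbit arc. This set contains $t=0$, so it is all of $[-\tau,\tau]$.

Letting $s\to-\infty$ gives $g_t(p)\in\Delta\times\bar\sigma$. Since $g_t(p)$ is singular, it lies in $\Delta\times\{0\}$, which is contained in the leaf of $p$. This proves B(3).

### Step 5. Orientations

Let $p$ be a regular point of the hypersurface $C$. Use the symmetries $(y,z)\mapsto(-y,-z)$ and $(x_1,y_1)\mapsto(-x_1,-y_1)$ to choose a positively cooriented regular model in which $F$ is a positive multiple of $y_1$. Along $C$, the field $X_F$ is then a positive multiple of $-\partial_{x_1}$.

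Use the set-up of Section 3.1 with $\Lambda=Z\cap Q\subset C$. Let $G=\chi F'$, where $\chi\ge0$ is compactly supported in $W$ and equals $1$ near $q$. Let $g_t$ be as in Lemma 3.4.

Corollary 4.1 and closedness of $Z$ give $g_t(Z)=Z$. Fix a small $t>0$. By Steps 2 and 3, $g_t(o)=(be_1,0,0)$ with $b\ne0$. We must show $b<0$.

Suppose $b>0$. Choose a smooth $f$ on $\mathbb T^n$ which, over the projection of $B$, is a nondecreasing function of $x_1$ alone, vanishes for $x_1\le b/2$, and is positive at $be_1$. For $s>0$ we have $y_1\ge0$ on $j^1(sf)\cap B$, so $G\ge0$ on the image of this set under $h$.

Lemma 3.4 gives $a_s\in j^1(sf)$ such that $g_t(a_s)$ lies over $be_1$ and has $z>0$. Any limit point $a$ of $a_s$ as $s\to0$ lies in $Z$, and $g_t(a)\in Z$ lies over $be_1$. Thus $g_t(a)=g_t(o)$, so $a_s\to o$.

Since $f$ vanishes near $0$, we have $a_s\in Z$ for small $s$. Then $g_t(a_s)\in Z$ has $z=0$, a contradiction. This proves B(4). ∎

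### Proof of Corollary C

By B(2), there are regular models $\pi$ at $p$ and $\pi'$ at $h(p)$. Step 2 for $h^{-1}$ gives $\pi'\circ h=\bar h\circ\pi$ near $p$, with $\bar h$ continuous. Step 2 for $h$ supplies the inverse germ.

Let $\ell$ be a Legendrian in the reduction such that $\bar h(\ell)$ is a $C^1$ submanifold. Locally,
$$h(\pi^{-1}\ell)=\pi'^{-1}(\bar h(\ell)).$$
This set is a $C^1$ submanifold, so it is Legendrian by Theorem A(2). Hence $\bar h(\ell)$ is Legendrian.

The last assertion follows because every vector in a contact plane is tangent to some Legendrian. ∎
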